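\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Wc}{\mathcal W}
\newcommand{\vr}{{\rm v}}
\newcommand{\ir}{{\rm i}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\eps}{\varepsilon}
\def\proof{{\noindent\bf Proof. }}
\def\endproof{\hbox{ }\hfill$\Box$\medskip}

\title{A martingale control formulation for the algorithmic threshold of vector spin glasses}
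\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the largest energy that Lipschitz algorithms can reach in mean-field spin glasses with vector spins. The spin sets are arbitrary compact sets, there may be several species, and the covariance need not be convex. The threshold is the value of a martingale control problem in weak formulation. Every Lipschitz algorithm asymptotically defines an admissible control whose reward equals its energy. Conversely, an optimal control exists and yields an efficient algorithm, without any PDE. This gives the threshold of the bipartite Sherrington--Kirkpatrick model and of the Potts spin glass. For the balanced Potts model, the ratio of the threshold to the ground state energy tends to $2\sqrt2/3$ as the number of colours grows.
\end{abstract}

\section{Introduction and notations}

In the wake of \cite{Sub,Mon}, El Alaoui, Montanari and Sellke \cite{AMS} designed message passing algorithms to maximize over $\{-1,1\}^N$ a Gaussian polynomial $H$ with covariance $N\xi(x\cdot x'/N)$. For large $N$, a coordinate of the iterates behaves like a martingale $M=\int_0^\cdot\alpha_t\,dW_t$, and the energy per site is
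\begin{equation}\label{eq:scalar}
\E\int_0^1\sqrt{\xi''(t)}\,\alpha_t\,dt,\qquad\mbox{subject to }|M_1|\le1\mbox{ and }\E[M_t^2]=t .
\end{equation}
The best $\alpha$ is obtained from the Parisi PDE by verification, provided that an extended Parisi functional has a minimizer. External fields are treated in \cite{Sel}. For even $\xi$, Huang and Sellke \cite{HS1} proved that no algorithm with Lipschitz dependence on the disorder exceeds the infimum of this functional. They later found the threshold of multi-species \emph{spherical} models \cite{HS2}. Stochastic control characterizations are also available for projection pursuit \cite{MZ,HSS}.

To our knowledge, the threshold has remained open for multi-species Ising models, such as the bipartite Sherrington--Kirkpatrick model, and for vector spins, such as the Potts spin glass that governs Max-$k$-Cut on random graphs of large degree \cite{JKS}. The upper bound of \cite{HS1} is an interpolation argument which needs convexity, and the one of \cite{HS2} uses the geometry of spheres. On the algorithmic side, there is no known smooth solution of a Parisi PDE to which verification could be applied.

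We note that \eqref{eq:scalar} can be read as a price impact problem. Add the term $\frac12\int_0^1\nu_t(\E[M_t^2]-t)dt$ for a multiplier $\nu\ge0$, take $c>\int_0^1\nu$, and set $1/f(t):=c-\int_t^1\nu$. Up to an additive constant, the Lagrangian is
$$
\E\Big[\frac c2M_1^2-\int_0^1\frac1{2f(t)}\Big(\alpha_t-f(t)\sqrt{\xi''(t)}\Big)^2dt\Big].
$$
This is the dual problem for the hedging of an option under the impact coefficient $f$. It was derived in \cite{BLSZ} from a smooth solution of a Bellman equation. Bouchard and Tan \cite{BT} then showed how to do without the equation, by working with laws of martingales. Their argument has two parts. First, each hedging strategy defines a martingale law whose reward \emph{equals} its price, so that the control problem is an upper bound. Second, an optimal law can be converted into an explicit, path-dependent strategy.

The purpose of this paper is to prove two analogous statements for general vector spin glasses. The control problem becomes
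\begin{equation}\label{eq:intro}
\sup\ \E[M_1\cdot Y_1]\qquad\mbox{subject to}\qquad{\rm Cov}(Y_t)\le\nabla\xi\big(\E[M_tM_t^\top]\big),\quad t\in[0,1].
\end{equation}
Here $M$ is a martingale in the convex hull of the spin set, and $Y$ is a continuous Gaussian martingale, the local field. The constraint plays the role of the impact: the second moment of $M$ determines how much noise is available for $M$ to correlate with.

Theorem \ref{thm:main} states that the value of \eqref{eq:intro} is the exact threshold of Lipschitz algorithms. The upper bound comes from an identity, obtained by Gaussian integration by parts. It involves no maximum over configurations, which is why convexity is irrelevant. We then derive a Parisi-type formula, and we compute the threshold of the Potts model with many colours. As in the works above, the hardness statement concerns Lipschitz algorithms and not all polynomial time algorithms. We do not study uniqueness or regularity of optimal controls.

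Several ingredients are borrowed. The use of correlated copies of the disorder and of the concentration of their overlaps comes from \cite{HS1,HS2,HSS}. Proving conditional normality with two nearly orthogonal copies is the method of \cite{DF}. Our algorithm moves by orthogonal increments, as in \cite{Sub,Mon,AMS}, and is analysed by the conditioning technique of \cite{Bol}. Martingale representations of Parisi functionals appear in \cite{AC,AMS,Mou2}.

\medskip
{\bf Notations.} (i). $\mathbb S_+$ is the set of symmetric positive semi-definite $D\times D$ matrices, with its usual order $\le$. We set $A\cdot A':=\tr(A^\top A')$, and $A^+$ is the pseudo-inverse. Euclidean norms are written $|\cdot|$ in fixed dimension. When the dimension grows with $N$, we write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$.

(ii). A configuration is a matrix $x\in\R^{N\times D}$. Its $i$-th row is identified with a vector $x_i\in\R^D$, and $\nabla_i$ is the gradient in this variable. We set
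$$
\bar x:=\frac1N\sum_ix_i,\qquad R(x,x'):=\frac1N\sum_ix_i(x_i')^\top .
$$

(iii). The constant $C$ may change from line to line and never depends on $N$. The symbols $o_\P$ and $O_\P$ refer to $N\to\infty$. The set of dyadic points of $[0,1]$ is $\T$.

(iv). If $g$ is a standard Gaussian vector and $\varphi$ is $L$-Lipschitz, then $\E[g\varphi(g)]=\E[\nabla\varphi(g)]$, ${\rm Var}\,\varphi(g)\le\E\|\nabla\varphi(g)\|^2$ and $\P[\varphi(g)\ge\E\varphi(g)+t]\le e^{-t^2/2L^2}$. We refer to these facts as integration by parts, the Poincar\'e inequality and concentration.

\section{Dual formulation and algorithmic threshold}

We first describe the optimization problem and the class of algorithms. We then introduce the control problem and state our main result.

\subsection{Primal optimization problem}

We use the general polynomial models of \cite{Mou1}. Fix $D\ge1$, $p\ge2$ and, for $2\le k\le p$, a symmetric positive semi-definite operator $B_k$ on $(\R^D)^{\otimes k}$. Let
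$$
\Wc:=\bigoplus_{k=2}^p(\R^N)^{\otimes k}\otimes(\R^D)^{\otimes k}.
$$
An element of $\Wc$ is a family $(g_I)$, indexed by the tuples $I=(i_1,\dots,i_k)$, with $g_I\in(\R^D)^{\otimes k}$. The disorder $g$ is a standard Gaussian vector of $\Wc$, and the Hamiltonian is
$$
H(x)=H_g(x):=\langle g,\Psi(x)\rangle,\qquad\Psi(x)_I:=N^{-\frac{k-1}2}B_k(x_{i_1}\otimes\cdots\otimes x_{i_k}).
$$
Its covariance is
\begin{equation}\label{eq:cov}
\langle\Psi(x),\Psi(x')\rangle=N\xi(R(x,x')),\qquad\xi(A):=\sum_{k=2}^p\tr(B_k^2A^{\otimes k}).
\end{equation}
Since $\theta\cdot\nabla\xi(A)\theta$ is a sum of terms $\tr(B_k^2\,A\otimes\cdots\otimes\theta\theta^\top\otimes\cdots\otimes A)$, we have
\begin{equation}\label{eq:mono}
0=\nabla\xi(0)\le\nabla\xi(A)\le\nabla\xi(A')\quad\mbox{whenever }0\le A\le A'.
\end{equation}
Let $\Psi'$ be the differential of $\Psi$. Differentiating \eqref{eq:cov} in $x$ and $x'$ gives
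\begin{equation}\label{eq:grad}
\langle\Psi'(x)v,\Psi'(x')v'\rangle=N\,\nabla\xi(R(x,x'))\cdot R(v,v')\quad\mbox{if }R(x,v')=R(v,x')=0 .
\end{equation}

Each site $i$ has a species $s(i)\in\{1,\dots,r\}$, and the proportion of sites of species $s$ tends to $\lambda_s>0$. Its spin belongs to a nonempty compact set $K_{s(i)}\subset\R^D$. We write $\Kc_s$ for the convex hull of $K_s$, and set
$$
\Cc_N:=\prod_i\Kc_{s(i)},\qquad\Mc:=\sum_s\lambda_s\Kc_s .
$$

\begin{definition}
An $L$-Lipschitz algorithm is a map $\Ac:\Wc\to\Cc_N$ such that $\|\Ac(g)-\Ac(g')\|\le L\|g-g'\|$ for all $g,g'\in\Wc$.
\end{definition}

This is the class considered in \cite{HS1}. Our upper bound is uniform over it, and therefore also covers algorithms which use an independent random seed.

\begin{remark}\label{rem:W0}
{\rm A Gaussian tensor of order $k$ on $\R^N$ has injective norm at most $C\sqrt N$ with overwhelming probability, by the usual net argument. Hence there is a closed set $\Wc_0\subset\Wc$, with $\P[g\notin\Wc_0]\le e^{-N}$, such that
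\begin{equation}\label{eq:W0}
\begin{gathered}
|H_g(x)|\le CN,\qquad\|\nabla H_g(x)\|\le C\sqrt N,\\
\|\nabla H_g(x)-\nabla H_{g'}(x')\|\le C\big(\|x-x'\|+\|g-g'\|\big),
\end{gathered}
\end{equation}
for all $g,g'\in\Wc_0$ and all $x,x'$ in the smallest centered ball containing $\Cc_N$.}
\end{remark}

\begin{example}\label{ex:models}
{\rm (i) In the bipartite Sherrington--Kirkpatrick model, $D=r=2$, $K_s=\{\pm e_s\}$ and $\xi(A)=A_{11}A_{22}$. This function is not convex.

(ii) In the Potts spin glass with $D$ colours, $r=1$ and $K_1=\{e_1,\dots,e_D\}$. The Hamiltonian is $N^{-1/2}\sum_{i,j}g_{ij}\,x_i\cdot x_j$ with standard real Gaussian variables $g_{ij}$, so that $\xi(A)=|A|^2$.}
\end{example}

\subsection{The dual problem}

As in \cite{BT}, the probability space is part of the control.

\begin{definition}\label{def:rule}
A control rule is a probability space with a filtration $(\Fc_t)_{t\in[0,1]}$, carrying the following objects.

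{\rm (i)} An $\Fc_0$-measurable variable $\kappa$ with law $\lambda=(\lambda_s)$, and a martingale $M$ with $M_1\in\Kc_\kappa$.

{\rm (ii)} An adapted process $Y$ with $Y_0=0$ such that, for $u\le t$, $Y_t-Y_u$ is independent of $\Fc_u$ and has law $\mathcal N(0,\Sigma_t-\Sigma_u)$. Here $\Sigma:[0,1]\to\mathbb S_+$ is deterministic, continuous and nondecreasing, with $\Sigma_0=0$.

We set $Q_t:=\E[M_tM_t^\top]$. The rule is admissible if $\Sigma_t\le\nabla\xi(Q_t)$ for all $t\in[0,1]$.
\end{definition}

The function $Q$ is nondecreasing and may have jumps. For $m\in\Mc$, the value of the dual problem is
\begin{equation}\label{eq:v}
\vr(m):=\sup\big\{\E[M_1\cdot Y_1]\ :\ \mbox{admissible rules with }\E[M_1]=m\big\}.
\end{equation}
There is always such a rule, with $Y=0$. The value is finite because $M_1$ and $\Sigma_1$ are uniformly bounded.

\begin{example}
{\rm In the bipartite model, set $q_s(t):=\E[|M_t|^2\,|\,\kappa=s]$. The constraint reads $\Sigma_t\le{\rm diag}(\lambda_2q_2(t),\lambda_1q_1(t))$. The noise available to each species is thus set by the second moment of the other one.}
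\end{example}

\subsection{Main result}

\begin{theorem}\label{thm:main}
Fix $m\in\Mc$ and $\eps>0$.

{\rm (i)} The supremum in \eqref{eq:v} is attained.

{\rm (ii)} For every $L>0$, there exist $\delta,c>0$ such that, for $N$ large enough, the output $x=\Ac(g)$ of any $L$-Lipschitz algorithm satisfies
$$
\P\big[|\bar x-m|\le\delta,\ H(x)\ge N(\vr(m)+\eps)\big]\le e^{-cN}.
$$

{\rm (iii)} There exist $L>0$ and a sequence of $L$-Lipschitz algorithms whose outputs satisfy
$$
\P\big[|\bar x-m|\le\eps,\ H(x)\ge N(\vr(m)-\eps)\big]\longrightarrow1 .
$$
The same performance is achieved by a randomized algorithm with output in $\prod_iK_{s(i)}$, which uses a bounded number of evaluations of $\nabla H$ and $O(N)$ further operations.
\end{theorem}

In (iii), an operation is the sampling of a Gaussian variable, or the evaluation of a function of boundedly many real variables. These functions depend on the model, $m$ and $\eps$, but not on $N$.

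\begin{remark}
{\rm Let $U$ be a continuous function. Covering $\Mc$ by finitely many small balls, we deduce that the threshold for $H(x)/N+U(\bar x)$ is $\sup_{m\in\Mc}(\vr(m)+U(m))$. This includes external fields and ferromagnetic or antiferromagnetic terms.}
\end{remark}

Section \ref{sec:compute} explains how to compute $\vr$.

\section{Study of the dual control problem}

The proof of Theorem \ref{thm:main} requires a compactness property of control rules, and a discrete time version of an optimal rule.

\subsection{Compactness and existence of an optimal rule}

The next lemma applies to processes that satisfy Definition \ref{def:rule} only asymptotically.

\begin{lemma}\label{lem:compact}
For each $n$, let $\kappa^n$, $M^n$, $Y^n$ be defined on a space with filtration $(\Fc^n_t)$. Assume that $\kappa^n$ is $\Fc^n_0$-measurable with law tending to $\lambda$, that $M^n$ is a martingale with $M^n_1\in\Kc_{\kappa^n}$, and that $Y^n$ is adapted, with $Y^n_0=0$ and $\sup_{n,t}\E|Y^n_t|^2<\infty$. Assume also that, for some $\Sigma$ as in Definition \ref{def:rule},
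\begin{equation}\label{eq:cf}
\E\Big|\E\big[e^{\ir\theta\cdot(Y^n_t-Y^n_u)}\big|\Fc^n_u\big]-e^{-\frac12\theta\cdot(\Sigma_t-\Sigma_u)\theta}\Big|\longrightarrow0,\qquad u<t,\ \theta\in\R^D .
\end{equation}
Then there is a control rule with covariance $\Sigma$ such that, along a subsequence, $(\kappa^n,(M^n_t,Y^n_t)_{t\in\T})$ converges in law to $(\kappa,(M_t,Y_t)_{t\in\T})$. Along this subsequence,
$$
\E[M^n_1]\to\E[M_1],\qquad\E[M^n_1\cdot Y^n_1]\to\E[M_1\cdot Y_1],\qquad\E[M^n_t(M^n_t)^\top]\to Q_t\ \mbox{ for }t\in\T .
$$
The rule is admissible if $\Sigma_t\le\nabla\xi(Q_t)$ for $t\in\T$.
\end{lemma}

\proof The laws are tight for the product topology. Take a limit point, and let $\Fc_t$ be generated by $\kappa$ and $(M_u,Y_u)_{u\in\T,u\le t}$. Test the martingale property and \eqref{eq:cf} against bounded continuous functions of finitely many past variables. This shows that Definition \ref{def:rule} holds at dyadic times. The moments converge by uniform integrability.

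For $t\notin\T$, set $M_t:=\E[M_1|\Fc_t]$, and let $Y_t$ be the $L^2$ limit of $Y_u$ as $u\uparrow t$ in $\T$. Since $\Sigma$ is continuous, $Y$ is continuous in $L^2$ and Definition \ref{def:rule} holds at all times. Finally, if $\Sigma_u\le\nabla\xi(Q_u)$ on $\T$, then $\Sigma_u\le\nabla\xi(Q_t)$ for all dyadic $u\le t$, by \eqref{eq:mono}. It remains to let $u\uparrow t$.
\endproof

\begin{proposition}\label{prop:exist}
The supremum in \eqref{eq:v} is attained by a rule for which $\Sigma$ is Lipschitz and $M_1\in K_\kappa$ a.s.
\end{proposition}

\proof The time change $u\mapsto\max\{t:\tr\,\Sigma_t\le u\,\tr\,\Sigma_1\}$ preserves admissibility and $(M_1,Y_1)$. We can thus take a maximizing sequence with $\tr\,\Sigma^n_t=t\,\tr\,\Sigma^n_1$. The functions $\Sigma^n$ are nondecreasing, and hence uniformly Lipschitz. Along a subsequence they converge uniformly, and Lemma \ref{lem:compact} provides an optimal rule.

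By Carath\'eodory's theorem and measurable selection, there is a kernel which assigns to each $y\in\Kc_s$ a probability measure on $K_s$ with barycenter $y$. Replace $M_1$ by a sample from this kernel, drawn with an independent variable that is added to $\Fc_1$. This leaves $\E[M_1]$ and the reward unchanged, and can only increase $Q_1$.
\endproof

This proves Theorem \ref{thm:main}(i).

\subsection{Discrete time rules with delay}

An algorithm can only use the field created by its previous iterate. We therefore delay the covariance by one step. Below, $\kappa$ has law $\lambda$, the variables $U_0,\dots,U_n\in\R$ and $\Gamma_1,\dots,\Gamma_n\in\R^D$ are standard Gaussian, and all are independent. Given $0=S_0\le\dots\le S_n$ in $\mathbb S_+$ and a bounded Borel function $f$, set
\begin{equation}\label{eq:hat}
\begin{gathered}
\hat M_j:=\E\big[f(\kappa,U,\Gamma)\,\big|\,\kappa,U_0,\dots,U_j,\Gamma_1,\dots,\Gamma_j\big],\qquad\hat Q_j:=\E[\hat M_j\hat M_j^\top],\\
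\hat Y_j:=\sum_{l=1}^j(S_l-S_{l-1})^{1/2}\Gamma_l .
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:discrete}
For each $n\ge1$, one can choose $(S_j)$ and $f$ so that $\hat M_n\in K_\kappa$ a.s., $\E[\hat M_n]=m$ and $S_{j+1}\le\nabla\xi(\hat Q_j)$ for $0\le j<n$. Moreover, $J_n:=\E[\hat M_n\cdot\hat Y_n]$ tends to $\vr(m)$ as $n\to\infty$.
\end{lemma}

\proof Take the rule of Proposition \ref{prop:exist}. Set $a_0:=0$ and $a_j:=\Sigma_{j/n}-\Sigma_{(j-1)/n}$. After adding independent Gaussian variables to the filtration, we can write $Y_{j/n}-Y_{(j-1)/n}=a_j^{1/2}\Gamma_j$, where $\Gamma_j$ is standard Gaussian, $\Fc_{j/n}$-measurable and independent of $\Fc_{(j-1)/n}$.

Let $S_j:=\Sigma_{(j-1)/n}$ for $j\ge1$, so that $S_j-S_{j-1}=a_{j-1}$. Recall that $|a^{1/2}-b^{1/2}|^2\le C|a-b|$ on $\mathbb S_+$. With $\dot\Sigma:=0$ at negative times, we obtain
$$
\E|Y_1-\hat Y_n|^2=\sum_{j=1}^n|a_j^{1/2}-a_{j-1}^{1/2}|^2\le C\int_0^1|\dot\Sigma_t-\dot\Sigma_{t-1/n}|\,dt\longrightarrow0 .
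$$
Thus $\E[M_1\cdot\hat Y_n]\to\vr(m)$.

Now use $U_j$ to sample $M_{j/n}$ from its conditional law given $\kappa$, $(M_{l/n})_{l<j}$ and $(\Gamma_l)_{l\le j}$, successively for $j=0,\dots,n$. This reproduces the joint law of $\kappa$, $(M_{j/n})$ and $(\Gamma_j)$. The sampled sequence is a martingale in the filtration used in \eqref{eq:hat}, and we let $f(\kappa,U,\Gamma)$ be its last term. Then $\hat Q_j=Q_{j/n}$, and $S_{j+1}\le\nabla\xi(\hat Q_j)$ by admissibility.
\endproof

The available field may have a larger covariance than the one prescribed by the rule. The excess can be stored and used later.

\begin{lemma}\label{lem:split}
Let $W_0=0,W_1,\dots,W_n$ be a centered Gaussian sequence with independent increments and ${\rm Cov}(W_j)\ge S_j$. Let $V_1,\dots,V_n$ be standard Gaussian vectors of $\R^D$, independent of each other and of $W$. Then there are independent standard Gaussian vectors $\Gamma_1,\dots,\Gamma_n$ such that, for each $j$, $\Gamma_j$ is a linear function of $(W_l,V_l)_{l\le j}$ and $W_j-\hat Y_j$ is independent of $(\Gamma_l)_{l\le j}$.
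\end{lemma}

\proof Suppose that $\Gamma_1,\dots,\Gamma_j$ have been constructed. Then $\rho:=W_{j+1}-\hat Y_j$ is independent of them. Its covariance $T={\rm Cov}(W_{j+1})-S_j$ dominates $a:=S_{j+1}-S_j$. Hence $a^{1/2}T^+a^{1/2}\le I$ and $TT^+a^{1/2}=a^{1/2}$. Set
$$
\Gamma_{j+1}:=a^{1/2}T^+\rho+(I-a^{1/2}T^+a^{1/2})^{1/2}V_{j+1}.
$$
This vector is standard Gaussian, independent of $(\Gamma_l)_{l\le j}$, and $\E[\rho\,\Gamma_{j+1}^\top]=a^{1/2}$. Therefore $W_{j+1}-\hat Y_{j+1}=\rho-a^{1/2}\Gamma_{j+1}$ is uncorrelated with $(\Gamma_l)_{l\le j+1}$. All these variables are jointly Gaussian.
\endproof

\section{Proof of Theorem \ref{thm:main}}

\subsection{The key ingredient}

We show that a Lipschitz algorithm defines an approximate control rule whose reward is its energy. The martingale is the conditional expectation of the output at a random site, as the disorder is gradually revealed. The process $Y$ is the cavity field at this site.

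\begin{proposition}\label{prop:key}
Let $x=\Ac(g)$ for an $L$-Lipschitz algorithm. There is a filtered space carrying an $\Fc_0$-measurable $\kappa$, whose law is given by the proportions of the species, a martingale $M$ with $M_1\in\Kc_\kappa$, and an adapted process $Y$ with $Y_0=0$, with the following properties. Set $Q_t:=\E[M_tM_t^\top]$ and $\Sigma_t:=t\nabla\xi(Q_t)$. Then, for $u<t$ and $\theta\in\R^D$,
\begin{gather}
\E[M_1]=\E[\bar x],\qquad|Q_t-Q_u|\le C(t-u),\qquad\E|Y_t|^2\le C,\label{eq:k1}\\
\big|\E[M_1\cdot Y_1]-\E[H(x)]/N\big|\le C/\sqrt N,\label{eq:k2}\\
\E\Big|\E\big[e^{\ir\theta\cdot(Y_t-Y_u)}\big|\Fc_u\big]-e^{-\frac12\theta\cdot(\Sigma_t-\Sigma_u)\theta}\Big|^2\le C|\theta|^2/\sqrt N.\label{eq:k3}
\end{gather}
The constant $C$ depends only on $L$ and the model.
\end{proposition}

\proof {\bf 1.} \emph{Construction.} Let $(g(t))_{t\in[0,1]}$ be a standard Brownian motion in $\Wc$ with $g(1)=g$. Let $\iota$ be an independent uniform site, and let $\Fc_t$ be generated by $\iota$ and $g(u)$, $u\le t$. The matrix $x(t):=\E[x|\Fc_t]$ belongs to $\Cc_N$ and is an $L$-Lipschitz function of $g(t)$.

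Let $z^i$ be obtained from $\E[x\,|\,(g_I)_{I\not\ni i}]$ by setting its $i$-th row to zero, and let $z^i(t):=\E[z^i|\Fc_t]$. The process $z^i(\cdot)$ depends only on the Brownian motions $g_I(\cdot)$ with $I\not\ni i$. Define
$$
Y^i_t:=\nabla_iH_{g(t)}(z^i(t)),\qquad\kappa:=s(\iota),\qquad M_t:=x_\iota(t),\qquad Y_t:=Y^\iota_t .
$$
Then $\E[M_1]=\E[\bar x]$ and $Q_t=\E[R(x(t),x(t))]$. Each entry $x_i^a$ of $x$ is $L$-Lipschitz in $g$. The Poincar\'e inequality, applied conditionally on $\Fc_u$, gives $\tr(Q_t-Q_u)\le DL^2(t-u)$.

We also have $\sum_I\|\partial_{g_I}x\|^2\le DNL^2$, and each tuple $I$ contains at most $p$ sites. Apply the Poincar\'e inequality in the variables $(g_I)_{I\ni i}$, sum over $i$, and use Jensen's inequality. Since erasing one row has a bounded cost, we get
\begin{equation}\label{eq:cavity}
\frac1N\sum_i\E\|x(t)-z^i(t)\|^2\le C,\qquad t\in[0,1].
\end{equation}

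{\bf 2.} \emph{The energy identity.} Let $\psi_{ia}:=\partial\Psi/\partial x_i^a$. The vector $\psi_{ia}(x)\in\Wc$ is supported on the tuples $I\ni i$. On the ball of Remark \ref{rem:W0}, the map $\psi_{ia}$ is $C/\sqrt N$-Lipschitz, because its component of order $k$ is $N^{-(k-1)/2}$ times a sum of tensor products of one unit vector and $k-1$ copies of $x$, transformed by $B_k$. Integration by parts and the chain rule give
$$
\E[H(x)]=\sum_{i,a}\E\big\langle\psi_{ia}(x),\nabla_gx_i^a\big\rangle .
$$
The $a$-th coordinate of $Y^i_1$ is $\langle g,\psi_{ia}(z^i)\rangle$, and $z^i$ does not depend on $(g_I)_{I\ni i}$. Integrating by parts in these variables, we obtain
$$
N\,\E[M_1\cdot Y_1]=\sum_{i,a}\E\big\langle\psi_{ia}(z^i),\nabla_gx_i^a\big\rangle .
$$
The two expressions differ by at most $CLN^{-1/2}\sum_i\E\|x-z^i\|$. This is at most $C\sqrt N$ by \eqref{eq:cavity}, which proves \eqref{eq:k2}.

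{\bf 3.} \emph{Conditional normality.} Fix $u<t$. Let $g'(\cdot)$ coincide with $g(\cdot)$ up to time $u$ and continue independently. We mark with a prime the objects built from it.

Fix $i$, write $z$ for $z^i$, and condition on all $g_I(\cdot)$, $g'_I(\cdot)$ with $I\not\ni i$. Then $(Y^i_u,Y^i_t,Y'^i_t)$ is a centered Gaussian vector. Since the $i$-th rows of $z(\cdot)$ and $z'(\cdot)$ vanish, \eqref{eq:grad} shows that its covariance has the blocks
\begin{align*}
{\rm Cov}(Y^i_u)&=u\nabla\xi(R(z(u),z(u))),&{\rm Cov}(Y^i_u,Y^i_t)&=u\nabla\xi(R(z(u),z(t))),\\
{\rm Cov}(Y^i_t)&=t\nabla\xi(R(z(t),z(t))),&{\rm Cov}(Y^i_t,Y'^i_t)&=u\nabla\xi(R(z(t),z'(t))),
\end{align*}
and those obtained by exchanging the two copies. In particular $\E|Y_t|^2\le C$, which completes \eqref{eq:k1}.

By \eqref{eq:cavity}, replacing $z$ by $x$ in these overlaps causes an $L^1$ error of at most $C/\sqrt N$, on average over $i$. The resulting overlaps are $C/\sqrt N$-Lipschitz functions of the Gaussian increments. They are thus within $C/\sqrt N$ of their means in $L^2$. These means are $Q_t$ for $R(x(t),x(t))$ and $Q_u$ for the three others, by the martingale property and the conditional independence of the two copies. Up to an $L^1$ error $C/\sqrt N$ on average over $i$, the block ${\rm Cov}(Y^i_t)$ is therefore $\Sigma_t$, and the three other blocks are $\Sigma_u$.

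Set $\Delta:=Y_t-Y_u$, $\Delta':=Y'_t-Y_u$ and $\phi:=e^{-\frac12\theta\cdot(\Sigma_t-\Sigma_u)\theta}$. We deduce that
$$
\big|\E[e^{\ir\theta\cdot\Delta}]-\phi\big|+\big|\E[e^{\ir\theta\cdot(\Delta-\Delta')}]-\phi^2\big|\le C|\theta|^2/\sqrt N .
$$
Since $\Delta$ and $\Delta'$ are independent and identically distributed given $\Fc_u$, the left-hand side of \eqref{eq:k3} equals $\E[e^{\ir\theta\cdot(\Delta-\Delta')}]-2\phi\,{\rm Re}\,\E[e^{\ir\theta\cdot\Delta}]+\phi^2$. This proves \eqref{eq:k3}.
\endproof

{\bf Proof of Theorem \ref{thm:main}(ii).} We claim that, for some $\delta>0$ and all large $N$, every $L$-Lipschitz algorithm with $|\E[\bar x]-m|\le2\delta$ satisfies $\E[H(x)]\le N(\vr(m)+\eps/2)$.

Otherwise, there are algorithms, along a sequence $N\to\infty$, with $\E[\bar x]\to m$ and $\E[H(x)]/N>\vr(m)+\eps/2$. Apply Proposition \ref{prop:key} to each of them. By \eqref{eq:k1}, the corresponding functions $Q^N$ converge uniformly along a subsequence, to some $Q$. By \eqref{eq:k3}, Lemma \ref{lem:compact} applies with $\Sigma_t=t\nabla\xi(Q_t)\le\nabla\xi(Q_t)$. It yields an admissible rule with $\E[M_1]=m$. By \eqref{eq:k2}, its reward is at least $\vr(m)+\eps/2$, a contradiction.

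It remains to use concentration. The map $g\mapsto\bar x$ is $L/\sqrt N$-Lipschitz. If $|\E[\bar x]-m|>2\delta$, the event $|\bar x-m|\le\delta$ thus has exponentially small probability. In the other case, note that $g\mapsto H_g(\Ac(g))/N$ is bounded and $C/\sqrt N$-Lipschitz on $\Wc_0$, by \eqref{eq:W0} and $\|\Psi(x)\|\le C\sqrt N$. Extend it to $\Wc$ with the same bounds. This changes its mean by $o(1)$, since $|H(x)|\le C\sqrt N\|g\|$ and $\P[g\notin\Wc_0]\le e^{-N}$. Hence $H(x)$ exceeds its mean by $N\eps/2$ with exponentially small probability.
\endproof

\subsection{Construction of the algorithm}

We now convert an optimal rule into an algorithm. At each step, we extract an exactly standard Gaussian matrix from the gradient of $H$ and feed its rows to the rule.

\medskip
{\bf Proof of Theorem \ref{thm:main}(iii).} Fix $n\ge1$ and $\eta\in(0,1)$.

{\bf 1.} \emph{The one-site recursion.} Take $(S_j)$ and $f$ from Lemma \ref{lem:discrete}. Approximate each $f(s,\cdot)$ in $L^2$ by a Lipschitz function, and project it onto $\Kc_s$. From now on, $\hat M_j$ and $\hat Q_j$ are defined by \eqref{eq:hat} from this approximation. Each $\hat M_j$ is then a Lipschitz function of the Gaussian variables, with values in $\Kc_\kappa$. If the approximation is close enough,
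\begin{equation}\label{eq:approx}
\begin{gathered}
S_{j+1}\le\nabla\xi(\hat Q_j)+\eta I,\qquad\E[\hat M_n\cdot\hat Y_n]\ge J_n-\eta,\\
|\E[\hat M_n]-m|\le\eta,\qquad\E[{\rm dist}(\hat M_n,K_\kappa)^2]\le\eta .
\end{gathered}
\end{equation}
With $\hat Q_{-1}:=0$ and independent standard Gaussian vectors $G_1,\dots,G_n\in\R^D$, set
$$
A_j:=\nabla\xi(\hat Q_j)-\nabla\xi(\hat Q_{j-1})+\eta I,\qquad W_{j+1}:=\sum_{l=0}^jA_l^{1/2}G_{l+1}.
$$
Then ${\rm Cov}(W_j)\ge S_j$, and we can let $(\Gamma_j)$ be given by Lemma \ref{lem:split}. With $\zeta:=(U,V)$, this expresses
$$
\hat M_j=F_j(\kappa,\zeta,G_1,\dots,G_j)
$$
for functions $F_j$ that are Lipschitz in the Gaussian variables and take values in $\Kc_\kappa$. The centered vector $W_{j+1}-\hat Y_{j+1}$ is independent of $(\hat M_j,\hat M_{j+1})$. Since $\hat M$ and $\hat Y$ are martingales in the filtration of \eqref{eq:hat} and $\hat Y_0=0$,
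\begin{equation}\label{eq:reward}
\sum_{j=0}^{n-1}\E[(\hat M_{j+1}-\hat M_j)\cdot W_{j+1}]=\sum_{j=0}^{n-1}\E[(\hat M_{j+1}-\hat M_j)\cdot\hat Y_{j+1}]=\E[\hat M_n\cdot\hat Y_n].
\end{equation}

{\bf 2.} \emph{The iteration.} Draw independent copies $\zeta_1,\dots,\zeta_N$ of $\zeta$, and independent standard Gaussian matrices $Z^0,\dots,Z^{n-1}\in\R^{N\times D}$. Given $G^1,\dots,G^j\in\R^{N\times D}$, let $x^j\in\Cc_N$ have the rows
$$
x^j_i:=F_j(s(i),\zeta_i,G^1_i,\dots,G^j_i).
$$
Let $E_j\subset\R^N$ be the span of the columns of $x^0,\dots,x^j$, and $E_{-1}:=\{0\}$. Let $P_j$ be the orthogonal projection onto $E_j$, and $P_j^\perp:=I-P_j$. For $j<n$, set
\begin{align*}
\check x^j&:=P_{j-1}x^j,\qquad w^j:=P_j^\perp\big(\nabla H(x^j)-\nabla H(\check x^j)\big),\\
A^N_j&:=\nabla\xi(R(x^j,x^j))-\nabla\xi(R(\check x^j,\check x^j))+\eta I,\\
G^{j+1}&:=\big(w^j+\sqrt\eta\,P_j^\perp Z^j\big)(A^N_j)^{-1/2}+P_jZ^j .
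\end{align*}
Note that $A^N_j\ge\eta I$, by \eqref{eq:mono}. The output is $x^n$, and we also write $\check x^n:=P_{n-1}x^n$. The computation takes $2n$ gradient evaluations and $O(N)$ further operations.

{\bf 3.} \emph{The law of $(G^j)$.} Let $\Pi_j$ be the orthogonal projection of $\Wc$ onto the span of the tensor products that have at most one of their $\R^N$-factors outside $E_j$. These projections increase with $j$, and $\Pi_{-1}=0$. Expanding $x=P_jx+P_j^\perp x$ gives
\begin{equation}\label{eq:Pi}
\Pi_j\Psi(x)=\Psi(P_jx)+\Psi'(P_jx)P_j^\perp x .
\end{equation}
Let $\Gc_0$ be generated by $(\zeta_i)$, and let $\Gc_{j+1}$ be generated by $\Gc_j$, $\Pi_jg$ and $Z^j$. If the columns of $x$ are in $E_j$, then $\nabla H(x)$ depends on $g$ only through $\Pi_jg$. By induction, $G^j$, $x^j$ and $\Pi_j$ are $\Gc_j$-measurable.

Moreover, given $\Gc_j$, the vector $(I-\Pi_{j-1})g$ has law $\mathcal N(0,I-\Pi_{j-1})$ and is independent of $(Z^l)_{l\ge j}$. Indeed, if this holds at step $j$, then $(\Pi_j-\Pi_{j-1})g$ and $(I-\Pi_j)g$ are independent given $\Gc_j$, so that it holds at step $j+1$.

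Let $v$ have its columns in $E_j^\perp$. Differentiating \eqref{eq:Pi}, written for $j-1$, gives $\Pi_{j-1}\Psi'(x^j)v=\Psi'(\check x^j)v$. Thus
$$
\langle w^j,v\rangle=\big\langle g,(I-\Pi_{j-1})\Psi'(x^j)v\big\rangle .
$$
Given $\Gc_j$, this is a centered Gaussian variable. By \eqref{eq:grad}, its variance is
$$
\|\Psi'(x^j)v\|^2-\|\Psi'(\check x^j)v\|^2=N(A^N_j-\eta I)\cdot R(v,v).
$$
Since $P_j^\perp Z^j$ and $P_jZ^j$ are conditionally independent, $G^{j+1}$ is a standard Gaussian matrix independent of $\Gc_j$. The vectors $(\zeta_i,G^1_i,\dots,G^n_i)$, $i\le N$, are therefore independent and standard Gaussian. By the law of large numbers, empirical averages converge to the expectations of Step 1. In particular, $R(x^j,x^l)\to\hat Q_{j\wedge l}$ in probability.

Select a maximal linearly independent family among the coordinates of $\hat M_0,\dots,\hat M_j$. A linear relation which holds a.s.\ holds identically for the continuous functions $F_l$. The corresponding columns thus span $E_j$. Their Gram matrix, divided by $N$, has an invertible limit. Setting $\delta^j:=x^{j+1}-x^j$, we have $R(x^l,\delta^j)\to0$ for $l\le j$, and we deduce that
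\begin{equation}\label{eq:orth}
\|P_j\delta^j\|=\|\check x^{j+1}-x^j\|=o_\P(\sqrt N),\qquad A^N_j=A_j+o_\P(1).
\end{equation}

{\bf 4.} \emph{The energy.} Given $\Gc_{j+1}$, the variable $\langle g,(I-\Pi_j)\Psi(x^{j+1})\rangle$ is centered Gaussian with variance at most $CN$. In the same way, $H(x^0)=O_\P(\sqrt N)$. Using \eqref{eq:Pi}, then \eqref{eq:W0} and \eqref{eq:orth}, we obtain
\begin{align*}
H(x^{j+1})&=H(\check x^{j+1})+\langle\nabla H(\check x^{j+1}),P_j^\perp\delta^j\rangle+O_\P(\sqrt N)\\
&=H(x^j)+\langle P_j^\perp\nabla H(x^j),\delta^j\rangle+o_\P(N).
\end{align*}
The same two estimates, an induction on $j$ and $\nabla H(\check x^0)=0$ give
$$
P_j^\perp\nabla H(x^j)=P_j^\perp\sum_{l=0}^jw^l+o_\P(\sqrt N),\qquad\mbox{where }\ w^l=P_l^\perp\big(G^{l+1}(A^N_l)^{1/2}-\sqrt\eta\,Z^l\big).
$$
By \eqref{eq:orth} again,
$$
H(x^n)=\sum_{j=0}^{n-1}\sum_{l=0}^j\big\langle G^{l+1}A_l^{1/2}-\sqrt\eta\,Z^l,\ \delta^j\big\rangle+o_\P(N).
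$$
The law of large numbers, \eqref{eq:reward} and \eqref{eq:approx} now imply
$$
H(x^n)/N\ge J_n-\eta-Cn^2\sqrt\eta-o_\P(1),\qquad|\bar x^n-m|\le\eta+o_\P(1),
$$
where $C$ depends only on the model. Replace each row of $x^n$ by a nearest point of $K_{s(i)}$. By \eqref{eq:approx} and \eqref{eq:W0}, this changes $\bar x^n$ and $H(x^n)/N$ by at most $C\sqrt\eta+o_\P(1)$. Choosing $n$ large and then $\eta$ small, we obtain the announced performance, both before and after rounding.

{\bf 5.} \emph{The Lipschitz property.} For a small enough $c_0>0$, the following event has probability tending to one: $g\in\Wc_0$, $\|Z^j\|\le2\sqrt{DN}$ for all $j$, and the normalized Gram matrices of Step 3 are at least $c_0I$. Fix the seeds $(\zeta_i)$ and $(Z^j)$, and let $g,g'$ be two disorders for which this event occurs. We claim that
$$
\|x^j-x'^j\|+\sqrt N\,\|P_j-P'_j\|_{\rm op}+\sqrt N\,|A^N_j-A'^N_j|+\|G^{j+1}-G'^{j+1}\|\le C\|g-g'\|,
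$$
where $C$ may depend on $n$, $\eta$ and $(F_l)$. This follows by induction on $j$, treating the four terms in order. For the first, $F_j$ is Lipschitz. For the second, $P_j=X(X^\top X)^{-1}X^\top$, where $X$ consists of the selected columns. For the third, $\nabla\xi$ is locally Lipschitz. For the last, we use \eqref{eq:W0} and the fact that $A\mapsto A^{-1/2}$ is Lipschitz on $\{A\ge\eta I\}$. The bound on the first term also holds for $j=n$.

By Fubini's theorem, we can fix the seeds so that this event and the performance bound hold with probability tending to one in $g$. By Kirszbraun's theorem, the map $g\mapsto x^n$ extends from this event to $\Wc$ with the same Lipschitz constant. Composing it with the projection onto the convex set $\Cc_N$ gives the required algorithm.
\endproof

\section{Computing the threshold}\label{sec:compute}

We give two ways to evaluate $\vr$. The first is a general formula of Parisi type. The second is a direct analysis of the control problem, which we carry out for the Potts model.

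\subsection{A Parisi-type formula}

Let $\pi:[0,1]\to\mathbb S_+$ be Lipschitz and nondecreasing, with $\pi_0=0$. For $h\in\R^D$ and $\nu\in L^1([0,1];\mathbb S_+)$, set
$$
{\sf P}_\pi(h,\nu):=\sup\Big\{\E[M_1\cdot(h+Y_1)]+\frac12\int_0^1\nu_t\cdot(Q_t-\pi_t)\,dt\Big\}.
$$
The supremum is over all control rules with $\Sigma=\nabla\xi(\pi)$, admissible or not.

\begin{proposition}\label{prop:parisi}
For all $m\in\Mc$,
$$
\vr(m)=\sup_\pi\ \inf_{h,\nu}\ \big({\sf P}_\pi(h,\nu)-h\cdot m\big).
$$
\end{proposition}

\proof Fix $\pi$. The laws of $(\kappa,(M_t,Y_t)_{t\in\T})$ under the rules with $\Sigma=\nabla\xi(\pi)$ form a convex set, which is compact by Lemma \ref{lem:compact}. The expression inside the supremum is affine and continuous in the law, because the monotone function $Q$ is determined a.e.\ by its dyadic values. It is also affine and continuous in $(h,\nu)$. By the minimax theorem, the infimum in the statement equals
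$$
\vr_\pi(m):=\sup\big\{\E[M_1\cdot Y_1]\ :\ \Sigma=\nabla\xi(\pi),\ \E[M_1]=m,\ Q\ge\pi\mbox{ a.e.}\big\}.
$$
As $Q$ is nondecreasing and $\pi$ is continuous with $\pi_0=0$, the inequality $Q\ge\pi$ holds everywhere. These rules are admissible by \eqref{eq:mono}, so that $\vr_\pi(m)\le\vr(m)$.

Conversely, take the objects of Lemma \ref{lem:discrete}. Let $\pi$ interpolate linearly the values $\pi_{j/n}:=\hat Q_{j-1}$, with $\hat Q_{-1}:=0$. Let $Y$ be a Gaussian process with independent increments and covariance $\nabla\xi(\pi)$, and apply Lemma \ref{lem:split} to $W_j:=Y_{j/n}$. Let $\Fc_t$ be generated by $\kappa$, $U$, $V$ and $(Y_u)_{u\le t}$, and set $M_t:=\E[\hat M_n|\Fc_t]$.

For $t\in[j/n,(j+1)/n]$, the variable $\hat M_j$ is $\Fc_t$-measurable, so that $\E[M_t\hat M_j^\top]=\hat Q_j$. Hence
$$
Q_t-\hat Q_j=\E[(M_t-\hat M_j)(M_t-\hat M_j)^\top]\ge0,
$$
and $Q_t\ge\pi_t$. Finally, $W_n-\hat Y_n$ is independent of $\hat M_n$, so the reward is $J_n$. Thus $\vr_\pi(m)\ge J_n$, and we let $n\to\infty$.
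\endproof

\begin{remark}
{\rm Formally, ${\sf P}_\pi(h,\nu)=\sum_s\lambda_s\Phi_s(0,h)-\frac12\int_0^1\nu_t\cdot\pi_t\,dt$, where
$$
\partial_t\Phi_s+\frac12\dot\Sigma_t\cdot\nabla^2\Phi_s+\frac12\nabla\Phi_s\cdot\nu_t\nabla\Phi_s=0,\qquad\Phi_s(1,y)=\max_{\sigma\in K_s}\sigma\cdot y .
$$
For scalar Ising spins, $\pi_t=t$ and $\nu=\xi''\gamma$, one recognizes the extended Parisi functional of \cite{AMS,HS1}. None of our proofs uses this equation.}
\end{remark}

\subsection{The Potts model with many colours}

Consider Example \ref{ex:models}(ii) with the balanced magnetization $m_D:=(1/D,\dots,1/D)$. Proposition \ref{prop:opt} in the Appendix shows that the ground state energy over balanced configurations is equivalent to $\sqrt{2\log D/D}$ as $D\to\infty$. The threshold is smaller by the factor $2\sqrt2/3\approx0.943$.

\begin{theorem}\label{thm:potts}
In the Potts spin glass,
$$
\vr(m_D)=\Big(\frac43+o(1)\Big)\sqrt{\frac{\log D}D}\qquad\mbox{as }D\to\infty .
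$$
\end{theorem}

The lower bound below corresponds to greedy colouring in a random order. The same constant $4/3$ appears for greedy and online algorithms in the large average submatrix problem \cite{GL,BGG}.

\medskip
\proof The constraint is $\Sigma_t\le2Q_t$.

{\bf 1.} \emph{Lower bound.} Let $B$ be a Brownian motion in $\R^D$, and let $\tau$ be an independent uniform variable on $[0,1]$, included in $\Fc_0$. Set $Y:=\sqrt{2/D}\,B$. Let $M_1:=e_a$, where $a$ is the index of the largest coordinate of $B_\tau$, and let $M_t:=\E[M_1|\Fc_t]$. Then $\E[M_1]=m_D$ and
$$
Q_t\ge\E[{\bf 1}_{\{\tau\le t\}}M_1M_1^\top]=\frac tDI,
$$
so the rule is admissible. Its reward is $\sqrt{2/D}\;\E[\sqrt\tau]\;\E[\max_aB^a_1]$. We conclude because $\E[\sqrt\tau]=2/3$ and $\E[\max_aB_1^a]\sim\sqrt{2\log D}$.

{\bf 2.} \emph{Upper bound.} Take an admissible rule with $\E[M_1]=m_D$. For a colour $a$, let $\P_a$ be the probability measure with density $DM^a_1\le D$. The reward is $D^{-1}\sum_a\E_a[Y^a_1]$. Fix $a$ and an integer $n\ge1$. By admissibility,
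$$
\sigma(t):=\frac D2\Sigma^{aa}_t\le D\,\E[(M^a_t)^2]=\E_a[M^a_t]\le1 .
$$
Let $t_j:=\inf\{t:\sigma(t)\ge j/n\}\wedge1$ for $1\le j<n$, and $t_n:=1$. Let $\tau$ be the first $t_j$ with $M^a_{t_j}\ge1/n$, and $\tau:=1$ if there is none. By Doob's inequality, $\P[\tau<1]\le n/D$. Since the increments of $Y$ are independent of the past,
$$
\E_a[Y^a_1-Y^a_\tau]\le D\,\E\big[{\bf 1}_{\{\tau<1\}}|Y^a_1-Y^a_\tau|\big]\le n\sqrt{2/D}.
$$
Set $b(t):=(2\Sigma^{aa}_t\log D)^{1/2}=2(\sigma(t)\log D/D)^{1/2}$. A standard Gaussian variable $G$ satisfies $\E[(G-y)_+]\le e^{-y^2/2}$ for $y\ge0$. Therefore
$$
\E_a[Y^a_\tau-b(\tau)]\le D\sum_{j=1}^n\E\big[(Y^a_{t_j}-b(t_j))_+\big]\le n\sqrt{2/D}.
$$

It remains to bound $\E_a[\sqrt{\sigma(\tau)}]$. Let $1\le j<n$. If $t_j=1$, then $\sigma(\tau)\le j/n$. If $t_j<1$, then
$$
\frac jn=\sigma(t_j)\le\E_a[M^a_{t_j}]\le\frac1n+\P_a[\tau\le t_j].
$$
In both cases, $\P_a[\sigma(\tau)>j/n]\le1-(j-1)/n$. It follows that $\P_a[\sigma(\tau)>y]\le1-y+2/n$ for $y\in[0,1]$. Integrating against $dy/(2\sqrt y)$ gives $\E_a[\sqrt{\sigma(\tau)}]\le\frac23+\frac2n$. Altogether,
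$$
\E_a[Y^a_1]\le\Big(\frac43+\frac4n\Big)\sqrt{\frac{\log D}D}+2n\sqrt{\frac2D},
$$
and we take $n:=\lceil(\log D)^{1/4}\rceil$.
\endproof

\appendix
\section{Appendix: The ground state of the balanced Potts model}

For completeness, we prove the estimate with which Theorem \ref{thm:potts} is compared. We use a second moment over doubly stochastic matrices, as in \cite{AN}, combined with concentration, as in \cite{Fri}. Let $N$ be a multiple of $D$, and let $H^*$ be the maximum of $H$ over the configurations in which each colour is used $N/D$ times.

\begin{proposition}\label{prop:opt}
For $D\ge3$,
$$
\sqrt{\frac{2\log D}D}-2\sqrt{\frac{1+\log\log D}D}\le\liminf_N\frac{\E[H^*]}N\le\limsup_N\frac{\E[H^*]}N\le\sqrt{\frac{2\log D}D}.
$$
\end{proposition}

\proof The upper bound holds because $H^*$ is a maximum of at most $D^N$ centered Gaussian variables of variance $N/D$.

For a balanced $x$, let $Z_a(x)$ be $D/N$ times the sum of the $g_{ij}$ over the pairs of sites of colour $a$. These variables are independent and standard Gaussian, and $H(x)=\sqrt ND^{-1}\sum_aZ_a(x)$. Set $u:=(2N\log D/D)^{1/2}$, and let $X$ be the number of balanced $x$ with $Z_a(x)\ge u$ for all $a$. Then $\E[X]=e^{o(N)}$, and $X>0$ implies $H^*\ge N\sqrt{2\log D/D}$.

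For two balanced configurations, the matrix $A:=D\,R(x,x')$ is doubly stochastic, and $\E[Z_a(x)Z_b(x')]=A_{ab}^2$. Set $\rho_a:=\sum_bA_{ab}^2$ and $\rho'_b:=\sum_aA_{ab}^2$. Apply the exponential Markov inequality with the weights $\alpha_a:=u/(1+\rho_a)$ and $\beta_b:=u/(1+\rho'_b)$, and use $2\alpha_a\beta_b\le\alpha_a^2+\beta_b^2$. The probability that both configurations are counted in $X$ is then at most
$$
\exp\Big(-\frac{N\log D}D\Big(\sum_a\frac1{1+\rho_a}+\sum_b\frac1{1+\rho'_b}\Big)\Big).
$$
The number of pairs with a given $A$ is at most $\exp(2N\log D-\frac ND\sum_{a,b}A_{ab}\log(DA_{ab}))$. Their contribution to $\E[X^2]$ is thus at most $e^{N\Lambda}$, where $\Lambda$ is the average, over the $2D$ rows and columns $y$ of $A$, of
$$
\ell(y):=\frac{2|y|^2}{1+|y|^2}\log D-\sum_by_b\log(Dy_b).
$$
Let $\mu$ be the total mass of the entries of $y$ that exceed $(\log D)^{-2}$. Then
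$$
\frac{2|y|^2}{1+|y|^2}\le|y|\le\mu+\frac1{\log D}.
$$
Since $y_b\log(Dy_b)\ge-1/(eD)$ for the other entries,
$$
\sum_by_b\log(Dy_b)\ge\mu\log D-2\log\log D-1 .
$$
Hence $\ell(y)\le2+2\log\log D$. The number of possible matrices $A$ is polynomial in $N$, so that
$$
\P[X>0]\ge\frac{\E[X]^2}{\E[X^2]}\ge\exp\big(-2N(1+\log\log D)+o(N)\big).
$$
On the other hand, $\P[H^*\ge\E[H^*]+Nt]\le e^{-NDt^2/2}$ by concentration. Comparing the two bounds gives the result.
\endproof

\end{document}
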